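\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}

\newcommand{\ugdef}{\overset{\text{def}}{=}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\st}{\mathsf s}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\relen}[2]{H(#1\,|\,#2)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\law}{law}
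\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Boltzmann-Gibbs principle and quenched complexity]{On a Boltzmann-Gibbs principle and the quenched complexity of mean field spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quenched Sanov theorem for the empirical distribution of spins and local fields in the Sherrington-Kirkpatrick model, and in all multi-species models with finitely many spin values which are driven by a Gaussian tensor. The rate function is the entropy cost of a planted model, minimized under explicit finite dimensional entropy constraints. This gives a Boltzmann-Gibbs principle, at all temperatures, for every Hamiltonian which is a continuous functional of the empirical distribution. We deduce that the quenched complexity of the metastable states of Ising mixed $p$-spin models exists, and we identify it at every energy.
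\end{abstract}

\maketitle

\section{Introduction}

The free energy of the Sherrington-Kirkpatrick [SK] model is given by the Parisi formula \cite{g,t,panchenko}. The methods built around this formula have recently reached non-convex multi-species and vector models \cite{cim,bm,chi}, the perceptron \cite{openai,cm} and the Hopfield model \cite{hopfield}. The answers are expressed through hierarchical order parameters.

Classical statistical mechanics suggests a different route: count the configurations with a given empirical distribution, then balance energy against entropy. Bolthausen and Kistler \cite{bk,bk2} and Kistler and Sebastiani \cite{ks} carried this out for generalizations of Derrida's random energy models; see \cite{ss} for nonlinear functionals. There the quenched rate function is a relative entropy, restricted to those measures whose marginals satisfy a list of entropy constraints. The introduction of \cite{ks} points out that no treatment of this kind is available for the SK-model.

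Such a treatment would contain much more than the free energy. The standard example is the number of \emph{metastable states}, the configurations whose energy cannot be improved by flipping one spin. Their mean number was computed by Tanaka and Edwards \cite{te} and Bray and Moore \cite{braymoore}, see also \cite{adlo}. Bray and Moore predicted that near the ground state the mean overestimates the typical number exponentially. Second moment arguments apply to nearly stable states in regimes where the two agree \cite{mss,dgz}. We refer to \cite{mw,boursier,dl} for recent work on the complexity of Ising models. To our knowledge, it has remained open whether the typical number has an exponential growth rate at a general energy.

In this paper we prove the quenched large deviation principle for the empirical distribution of spins and local fields, for Gaussian interactions of any order and any number of species (Theorem \ref{teor_Gibbs}). As in \cite{ks}, the rate is an entropy cost subject to entropy constraints. The theorem gives the limiting free energy of every continuous functional of the empirical distribution, with no assumption of linearity, convexity or high temperature. We then obtain the quenched complexity of exact metastable states (Theorem \ref{teor_compl}). The proofs use neither Ruelle cascades, nor the Ghirlanda-Guerra identities, nor ultrametricity.

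The main point is that the free energy is always nearly attained by a \emph{quiet planting}. In a planting, one first draws a configuration together with finitely many auxiliary labels per site, and then a Gaussian disorder which fits these labels. The planting is quiet if this disorder has almost its original law. Quiet planting of the configuration alone is a familiar tool in phases where quenched and annealed averages agree \cite{aco,kz}. We show that with auxiliary labels it works in every phase. Since planted models are replica symmetric, both the cost and the quietness of a planting can be computed.

Several ingredients have precedents. Entropy criteria for the existence of labellings of random regular graphs appear in \cite{bbs}. The successive conditioning on local fields comes from Bolthausen \cite{bolt}, and the robustness of a large family of nearly orthogonal states is an idea of Subag \cite{subag}. The reduction of low degree polynomials to trees follows Montanari and Wein \cite{montwein} and Jones and Pesenti \cite{jp}. Our formula for planted models extends those of \cite{lm,glm}; its proof combines adaptive interpolation \cite{barbmac}, the Hamilton-Jacobi point of view \cite{dm} and Dafermos' argument on backward characteristics \cite{dafermos}. The removal of unstable spins in many rounds is in the spirit of Kim and Roche \cite{kr}.

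The variational problem runs over plantings of unbounded size, much as the Parisi formula runs over an unbounded number of levels. We do not solve it in closed form, and we do not derive a Parisi functional for nonlinear Hamiltonians.

\section{Definition of the model and main results}

Fix an integer $p\geq2$, a finite set $I$ of \emph{species} and a finite set $S$ of \emph{spins}. The elements of $\cA\ugdef I\times S$ are called \emph{letters}. For each $N$ the sites $i\in[N]=\{1,\dots,N\}$ carry deterministic species $\kappa_i$, whose empirical distribution converges to a probability vector $\lambda>0$. A \emph{configuration} is a vector $\sigma\in\cA^N$ with $\sigma_i\in\{\kappa_i\}\times S$. We write $\mu_N$ for the uniform measure on configurations, and $\mu$ for the product of $\lambda$ and the uniform measure on $S$.

Euclidean products and norms of vectors, matrices and tensors are denoted by $a\cdot b$ and $|a|$, and $|v|_N\ugdef|v|/\sqrt N$. The injective norm of a tensor, which for matrices is the operator norm, is $\|A\|$. Symmetric matrices are ordered as quadratic forms.

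The disorder is a tensor $G\in(\R^N)^{\otimes p}$ with independent centered Gaussian entries of variance $1/N$. Its law is $\gamma$. By a net argument $\|G\|$ has bounded moments, and $\PP[\|G\|>C_p]\leq e^{-N}$ for some constant $C_p$. For a tensor $A$ and $s\in[p]$, let $A_s[v_1,\dots,v_{p-1}]\in\R^N$ be $N^{1-p/2}$ times the contraction of $A$ with $v_1,\dots,v_{p-1}$ in the slots other than $s$. Thus
\begin{equation}\label{inj}
|A_s[v_1,\dots,v_{p-1}]|_N\leq\|A\|\,|v_1|_N\cdots|v_{p-1}|_N .
\end{equation}
With $1_a$ the indicator vector of $\{i:\sigma_i=a\}$, we collect the letter and the \emph{local fields} at site $i$, and form their empirical distribution:
\[
X_{\sigma,i}\ugdef\Big(\sigma_i,\ \big(G_s[1_{a_1},\dots,1_{a_{p-1}}]_i\big)_{s\in[p],\,a\in\cA^{p-1}}\Big),\qquad
L_{N,\sigma}\ugdef\frac1N\sum_{i=1}^N\delta_{X_{\sigma,i}} .
\]
We use the weak topology, with a compatible metric $\mathrm{dist}$. Let $\cK$ be the compact set of laws under which the fields have second moment at most $pC_p^2$. Almost surely, for large $N$, all $L_{N,\sigma}$ lie in $\cK$. The free energy of a functional $\Phi$ is
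\[
F_N(\Phi)\ugdef\frac1N\log\int e^{N\Phi(L_{N,\sigma})}\,\mu_N(d\sigma).
\]
Integrals of continuous functions of linear growth are continuous on $\cK$. In particular the SK-model corresponds to $p=2$ and a continuous linear $\Phi$.

A \emph{planting} $\tau$ consists of the following data:
\begin{itemize}
\item a finite set $X$ of \emph{labels} with a probability vector $\pi>0$, a surjection $c:X\to[k]$ which gives the \emph{cell} of a label, and a map $[k]\to\cA$. Each label thus has a letter and a species, whose laws we call $\pi_\cA$ and $\pi_I$;
\item a function $h:X\to\R^{\cU}$ with mean zero on each cell, where $\cU\ugdef[p]\times[k]^{p-1}$;
\item a tensor $B\in(\R^k)^{\otimes p}$ and a number $\theta\in(0,1)$.
\end{itemize}
Write $\R^d=\R^k\oplus\R^\cU$. The corresponding blocks of a $d\times d$ matrix $Q$ are $Q^{00},Q^{01},Q^{10},Q^{11}$, and $\Theta$ is the projection on $\R^\cU$. With $\pi_c$ the mass of the cell $c$, put
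\[
f(x)\ugdef\pi_{c(x)}^{-1/2}e_{c(x)}\in\R^k,\qquad w(x)\ugdef(f(x),h(x))\in\R^d .
\]
For $u=(s,c_1,\dots,c_{p-1})\in\cU$, let $E_u(v)$ be the product tensor with $v\in\R^d$ in slot $s$ and $e_{c_1},\dots,e_{c_{p-1}}$ in the other slots. We set
\[
J\ugdef B+\sum_{u\in\cU}E_u(e_u),\qquad \xi(Q)\ugdef J\cdot Q^{\otimes p}J .
\]

Here is the model which these data describe. For a partition $\alpha$ of $[N]$, let $P_\alpha$ be the orthogonal projection on the vectors which are constant on its cells, let $P_\alpha^\perp=\id-P_\alpha$, and
\[
\Pi^0_\alpha\ugdef P_\alpha^{\otimes p},\qquad
\Pi^1_\alpha\ugdef\sum_{s=1}^pP_\alpha^{\otimes(s-1)}\otimes P_\alpha^\perp\otimes P_\alpha^{\otimes(p-s)},\qquad
\Pi_\alpha\ugdef\Pi_\alpha^0+\Pi_\alpha^1 .
\]
These are orthogonal projections, and $\Pi_\alpha$ increases under refinement. To know $\Pi_\alpha G$ is to know all local fields generated by the cells of $\alpha$.

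Call $\tau$ an \emph{$N$-planting} if $N\pi$ is integer valued and $\pi_I$ is the empirical distribution of $\kappa$. In this case let $\bx$ be uniform among the vectors in $X^N$ with empirical distribution $\pi$ and species $\kappa$. It determines a configuration $\sigma$ and a partition into cells, whose projections we index by $\bx$. We write $f(\bx),h(\bx),w(\bx)$ for the matrices with rows $f(x_i),h(x_i),w(x_i)$. With an independent $Z\sim\gamma$, the \emph{planted disorder} is
\begin{equation}\label{planted}
G^\tau\ugdef\sqrt\theta\,K(\bx)+(\id-\theta\Pi^1_\bx)^{1/2}Z,\qquad K(\bx)\ugdef N^{-p/2}w(\bx)^{\otimes p}J .
\end{equation}
The fields of $G^\tau$ against the columns of $f(\bx)$ are, at a site with label $x$,
\[
y_u=\sqrt\theta\,J\cdot E_u(w(x))+\sqrt{1-\theta}\,z_u,\qquad u\in\cU,
\]
with independent standard Gaussians $z_u$, up to an error of order $N^{-1/2}$ in $|\cdot|_N$. Hence $L_{N,\sigma}$, computed with $G^\tau$, is close to the following law $\nu_\tau$. Draw $x\sim\pi$ and record its letter. As field of index $(s,a)$, record the sum of $(\pi_{c_1}\cdots\pi_{c_{p-1}})^{1/2}y_{(s,c_1,\dots,c_{p-1})}$ over all cells $c_1,\dots,c_{p-1}$ with letters $a_1,\dots,a_{p-1}$.

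We now attach two numbers to a planting. For $b\in\{I,\cA\}$, and for $d\times d$ matrices $R\geq0$ with $R^{11}<\id$, consider the single-site relative entropy
\[
\psi_b(R)\ugdef\sum_{j\in b}\pi_b(j)\,H\Big(\sum_{x\in X}\pi(x\,|\,j)\,\mathcal N\big(Rw(x),R-R\Theta R\big)\ \Big|\ \mathcal N(0,R)\Big),
\]
and set
\begin{equation}\label{def_D}
D_b(\tau)\ugdef\max\Big\{\psi_b(\theta\nabla\xi(Q))-\frac{\theta(p-1)}2\,\xi(Q)\Big\},
\end{equation}
where the maximum runs over all $Q\geq0$ with $Q^{00}\leq\id$ which solve
\begin{equation}\label{fixed}
Q=2\nabla\psi_b(\theta\nabla\xi(Q)).
\end{equation}
We will see in Section \ref{sec_planted} that this is well defined. The \emph{cost} of $\tau$ and the set of \emph{$\delta$-quiet} plantings are
\[
\cR(\tau)\ugdef\relen{\pi_\cA}{\mu}+D_\cA(\tau),\qquad
\mathcal C_\delta\ugdef\{\tau:\ \pi_I=\lambda,\ D_I(\tau)\leq\delta\}.
\]
Membership in $\mathcal C_\delta$ is one upper bound on a relative entropy for each solution $Q$ of \eqref{fixed}. These bounds take the place of the conditions $C_J$ of \cite{ks}. The \emph{quenched rate function} is
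\begin{equation}\label{def_J}
\fJ(\nu)\ugdef\lim_{\delta\downarrow0}\ \inf\big\{\cR(\tau):\ \tau\in\mathcal C_\delta,\ \mathrm{dist}(\nu_\tau,\nu)<\delta\big\}.
\end{equation}

\begin{teor}\label{teor_Gibbs}
The function $\fJ$ is lower semicontinuous, and infinite outside $\cK$. Almost surely, for every Borel set $U$,
\[
-\inf_{U^\circ}\fJ\leq\liminf_{N\to\infty}\frac1N\log\mu_N(L_{N,\sigma}\in U)\leq\limsup_{N\to\infty}\frac1N\log\mu_N(L_{N,\sigma}\in U)\leq-\inf_{\overline U}\fJ,
\]
and for every $\Phi$ which is continuous on $\cK$,
\begin{equation}\label{BG}
\lim_{N\to\infty}F_N(\Phi)=\sup_{\nu\in\cK}\{\Phi(\nu)-\fJ(\nu)\}.
\end{equation}
\end{teor}

Our second result concerns the mixed $p$-spin Hamiltonian on $\{\pm1\}^N$,
\begin{equation}\label{mixed}
H_N(\sigma)=\sum_{q=2}^p\beta_qN^{-(q-1)/2}\sum_{i_1,\dots,i_q}g_{i_1\dots i_q}\sigma_{i_1}\cdots\sigma_{i_q},
\end{equation}
with independent standard Gaussian couplings and $\beta_q$ not all zero. It fits the above setting with $2N$ sites, split into two species of size $N$, of which the second is auxiliary. Namely, for $i_1,\dots,i_q$ of the first species let $g_{i_1\dots i_q}$ be the normalized sum of the $G_{i_1\dots i_qj_{q+1}\dots j_p}$ over auxiliary sites $j_{q+1},\dots,j_p$. Then
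\[
\sigma_i\partial_iH_N(\sigma)=\mathfrak s(X_{\sigma,i}),\qquad \frac1NH_N(\sigma)=\int\mathfrak e\,dL_{2N,\sigma},
\]
for functions $\mathfrak s,\mathfrak e$ which do not depend on $N$, are linear in the fields, and vanish on the auxiliary species. Put
\[
\mathcal S(e)\ugdef\max\Big(0,\ \sup\Big\{\log2-2\fJ(\nu):\ \nu\in\cK,\ \nu(\mathfrak s<0)=0,\ \int\mathfrak e\,d\nu=e\Big\}\Big).
\]
For $O\subset\R$, let $\mathcal M_N(O)$ be the number of $\sigma\in\{\pm1\}^N$ with $H_N(\sigma)/N\in O$ for which no single spin flip increases $H_N$.

\begin{teor}\label{teor_compl}
Almost surely, for every interval $O$ of positive length,
\[
\sup_{O^\circ}\mathcal S\leq\liminf_{N\to\infty}\frac1N\log\big(1+\mathcal M_N(O)\big)\leq\limsup_{N\to\infty}\frac1N\log\big(1+\mathcal M_N(O)\big)\leq\sup_{\overline O}\mathcal S .
\]
\end{teor}

Since $\mathcal S$ is upper semicontinuous, both bounds tend to $\mathcal S(e)$ as $O$ shrinks around $e$. In other words, $\mathcal S$ is the quenched complexity.

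\section{The planted variational principle}\label{sec_planted}

In this section we explain the meaning of \eqref{def_D}. For an $N$-planting, set
\[
D^N(\tau)\ugdef\frac1N\relen{\law(G^\tau)}{\gamma},\qquad
\cR^N(\tau)\ugdef\frac1N\relen{\law(\sigma,G^\tau)}{\mu_N\otimes\gamma}\ \geq\ D^N(\tau).
\]

\begin{prop}\label{prop_RS}
Let $\tau_N$ be $N$-plantings with the same labels, cells and letters, whose remaining data converge to those of a planting $\tau$. Then $D^N(\tau_N)\to D_I(\tau)$ and $\cR^N(\tau_N)\to\cR(\tau)$.
\end{prop}

By the chain rule and Stirling's formula, the second claim says that $\frac1N\relen{\law(G^{\tau_N}|\sigma)}{\gamma}$ tends to $D_\cA(\tau)$. So both claims have the same form: $\bx$ is uniform among the label vectors with empirical distribution $\pi$ and with prescribed species ($b=I$) or prescribed letters ($b=\cA$). We treat them together and drop the index $b$. We also drop the index $N$ from the data of $\tau_N$; this changes $\xi$ and $\psi$ by $o(1)$, locally uniformly.

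We need three properties of $\xi$ on nonnegative matrices. First, expanding the tensor powers shows that $\nabla\xi$ is nonnegative and increasing. A function with increasing gradient is convex along the segment between two comparable matrices, so
\begin{equation}\label{dirconv}
\xi(Q')\geq\xi(Q)+\nabla\xi(Q)\cdot(Q'-Q)\qquad\text{if }Q'\geq Q\text{ or }Q'\leq Q .
\end{equation}
Second, $\nabla\xi(Q)^{11}$ is the direct sum of $p$ copies of $(Q^{00})^{\otimes(p-1)}$, so
\begin{equation}\label{speed}
Q^{00}\leq\id\quad\Longrightarrow\quad\nabla\xi(Q)^{11}\leq\id .
\end{equation}
Third, if $r\mapsto Q_r\geq0$ is increasing and $r$ is random, then
\begin{equation}\label{cheb}
\E\,\xi(Q_r)\geq\xi(\E Q_r).
\end{equation}
Indeed, $(Q_r-Q_{r'})\otimes(Q_r^{\otimes n}-Q_{r'}^{\otimes n})\geq0$. Averaging over independent $r,r'$ gives, by induction on $n$, that $\E Q_r^{\otimes p}\geq(\E Q_r)^{\otimes p}$.

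We embed the planted model in a family indexed by
\[
\cD\ugdef\{(t,R):\ t\geq0,\ R\geq0,\ V\ugdef(1-t)\id-R^{11}>0\}.
\]
Under the \emph{reference law}, $A$ is distributed as $\sqrt t\,G$, and $Y=(Y^0,Y^1)\in\R^{N\times d}$ is independent of $A$, with independent rows of law $\mathcal N(0,R)$. For a label vector $\bx$ write $f=f(\bx)$, $h=h(\bx)$, so that $f^\top f=N\id$ and $f^\top h=0$. Let $A[f]\in\R^{N\times\cU}$ have columns $A_s[f_{c_1},\dots,f_{c_{p-1}}]$, and put $y=P_\bx^\perp(A[f]+Y^1)$. Define
\begin{align*}
\log\Lambda_\bx\ugdef{}&N^{1-p/2}(f^{\otimes p}B)\cdot A-\frac{tN}2|B|^2+f\cdot Y^0-\frac N2\tr R^{00}\\
&-\frac12\big|(h-y)V^{-1/2}\big|^2+\frac12|h|^2-\frac{N-k}2\log\det V .
\end{align*}
With $W\ugdef(f,(h-y)V^{-1})$, differentiation gives
\begin{equation}\label{grad}
\nabla_Y\log\Lambda_\bx=W,\qquad\nabla_A\log\Lambda_\bx=N^{1-p/2}W^{\otimes p}J,
\end{equation}
as well as the backward heat equations
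\begin{equation}\label{heat}
\partial_t\Lambda_\bx+\frac1{2N}\Delta_A\Lambda_\bx=0,\qquad\nabla_R\Lambda_\bx+\frac12\sum_{i=1}^N\nabla^2_{Y_i}\Lambda_\bx=0 .
\end{equation}
(The off-diagonal block of the second equation reads $f^\top(h-y)=0$.) Since $\Lambda_\bx=1$ when $t,R,A,Y$ vanish, $\Lambda_\bx$ is a probability density with respect to the reference law.

From now on $\E$ refers to the \emph{planted law}: $\bx$ is uniform and, given $\bx$, the pair $(A,Y)$ has density $\Lambda_\bx$. At $(t,R)=(\theta,0)$ the tensor $A/\sqrt\theta$ is distributed as in \eqref{planted}. Let $\cZ$ be the average of $\Lambda_\bx$ over $\bx$, and let $\la\cdot\ra$ be the posterior expectation given $(A,Y)$. We put
\[
D_N(t,R)\ugdef\frac1N\E\log\cZ,\qquad\widehat Q\ugdef\frac1N\la W\ra^\top\la W\ra,\qquad Q_N(t,R)\ugdef\E\widehat Q .
\]
Our goal is the limit of $D_N(\theta,0)$.

\begin{lem}\label{lem_basic}
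\begin{itemize}
\item[i)] $D_N$ is smooth on $\cD$. With $W,W'$ two independent posterior samples, $2\nabla_RD_N=Q_N$ and $2\partial_tD_N=\E\la\xi(W^\top W'/N)\ra$.
\item[ii)] $Q_N$ is increasing in $(t,R)$, and $Q_N^{00}\leq\id$.
\item[iii)] Where $V$ is bounded below, the entries of $W$ have bounded moments. On compact subsets of $\cD$ we have $\Var(\log\cZ)\leq CN$.
\item[iv)] $\psi$ is smooth, $2\nabla\psi$ satisfies \emph{ii)} and is bounded where $V$ is bounded below, and $D_N(0,\cdot)\to\psi$ locally uniformly.
\end{itemize}
\end{lem}

\begin{proof}
For i), write $ND_N$ as the reference expectation of $\cZ\log\cZ$ and use \eqref{grad} and \eqref{heat}.

For ii), realize $(A,Y)$ along an increasing path in $\cD$ as a process with independent increments under the reference law. By \eqref{heat}, $\cZ$ and $\nabla_Y\cZ$ are martingales. So $\la W\ra=\nabla_Y\cZ/\cZ$ is a martingale under the planted law, and $Q_N$ increases. Jensen's inequality gives $Q_N^{00}\leq\id$.

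For iii), note that $\log\Lambda_\bx$ is a concave quadratic function. Given $\bx$, the pair $(A,Y)$ is therefore Gaussian, with covariance at most the reference one. The matrix $(h-y)V^{-1}$ has mean $h$ and covariance $P_\bx^\perp\otimes(V^{-1}-\id)$, which gives the moment bounds. The variance bound follows from \eqref{grad} and the Gaussian Poincar\'e inequality, because by symmetry the law of $\log\cZ$ given $\bx$ does not depend on $\bx$.

For iv), let $t=0$ and let $\varphi_V$ be the centered Gaussian density with covariance $V$. The density of $\mathcal N(Rw(x),R-R\Theta R)$ with respect to $\mathcal N(0,R)$ is
\[
\ell_x(z)=e^{f(x)\cdot z^0-\frac12f(x)\cdot R^{00}f(x)}\,\frac{\varphi_V(h(x)-z^1+R^{10}f(x))}{\varphi_\id(h(x))} .
\]
It solves the single-site version of \eqref{heat}, so the properties of $\psi$ follow as above. Let $\rho$ be the planted law of $Y$. Let $\rho'$ be its law when $\Lambda_\bx$ is replaced by $\prod_i\ell_{x_i}(Y_i)$, and $\rho''$ its law when, in addition, the labels are independent with their original marginals.

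Since $\prod_i\ell_{x_i}(Y_i)\leq(\det V)^{-k/2}\Lambda_\bx$, we have $\rho'\leq C\rho$. Hence $0\leq\relen{\rho'}{\rho}\leq\log C$, and by iii) the means of $\log\cZ$ under $\rho$ and $\rho'$ differ by $O(\sqrt N)$. The entropy of $\rho'$ relative to the reference law is thus $ND_N(0,R)+O(\sqrt N)$. On the other hand $\rho'\leq N^C\rho''$, and $\rho''$ is the product of the single-site marginals of $\rho'$. So the same entropy equals $N\psi(R)+O(\log N)$.
\end{proof}

\begin{lem}\label{lem_HJ}
Let $\mathrm{err}_N\ugdef|2\partial_tD_N-\xi(Q_N)|$. For each compact subset of $\cD$ there is a sequence $\epsilon_N\to0$ such that
\[
\int\mathrm{err}_N(t,R_r)\,dr\leq\epsilon_N
\]
for every $t$ and every $C^1$ curve $r\mapsto(t,R_r)$ in this subset with $\partial_rR_r\geq\id$.
\end{lem}

\begin{proof}
By Lemma \ref{lem_basic} i) and iii), it suffices to show that the integrals of $\E\la|W^\top W'/N-\widehat Q|^2\ra$ and of $\E|\widehat Q-Q_N|$ tend to zero, uniformly in the curve.

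Let $\partial_\id$ be the derivative in $R$ in the direction $\id$. The quadratic variation of the martingale $\la W\ra$ gives $N\partial_\id\tr Q_N=\E|\nabla_Y\la W\ra|^2$. The $Nd\times Nd$ matrix $\nabla_Y\la W\ra$ is the posterior covariance $\Cov(W)$ plus a matrix of norm at most $\|V^{-1}\|$. Therefore
\[
\E\big\la|W^\top W'/N-\widehat Q|^2\big\ra\leq\frac C{N^2}\,\E\big[\|\Cov(W)\|\,\la|W|^2\ra\big]\leq\frac CN\big(1+N\partial_\id\tr Q_N\big)^{1/2}.
\]
By monotonicity $\partial_\id\tr Q_N\leq\frac d{dr}\tr Q_N(t,R_r)$, whose integral is bounded. This settles the first term.

Next let $0\leq e\leq\id$ and $s=N^{-1/4}$, and run the process along $R+ve$, $v\in[0,s]$. By It\^o's formula the increment of $\log\cZ$ is $\frac N2\int_0^se\cdot\widehat Q_v\,dv$ plus a martingale of variance $O(N)$. By Lemma \ref{lem_basic} iii), the average $\frac1s\int_0^se\cdot\widehat Q_v\,dv$ thus has standard deviation $O(N^{-1/4})$. As $\la W\ra$ is a martingale,
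\[
\E|\widehat Q_v-\widehat Q_0|\leq C\omega(R)^{1/2},\qquad\omega(R)\ugdef\tr\big[Q_N(t,R+s\,\id)-Q_N(t,R)\big].
\]
Letting $e$ run through a finite spanning set gives $\E|\widehat Q-Q_N|\leq C\omega(R)^{1/2}+CN^{-1/4}$. Finally $R_r+s\,\id\leq R_{r+s}$, so $\int\omega(R_r)\,dr\leq Cs$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_RS}]
Fix $\theta<\theta'<\theta''<1$. On $\{t\,\id+R^{11}\leq\theta''\id\}$, all values of $Q_N$ and $2\nabla\psi$ lie in a compact convex set $\cQ=\{Q\geq0:\ Q^{00}\leq\id,\ \tr Q\leq C\}$. All arguments below take place in a fixed compact subset of $\cD$. Enlarge the corresponding $\epsilon_N$ so that it also bounds $|D_N(0,\cdot)-\psi|$, and put $\rho=\epsilon_N^{1/4}$.

For $t\,\id+R^{11}\leq\theta'\id$ and $Q\in\cQ$, by \eqref{speed} we may define
\[
\mathcal P(t,R,Q)\ugdef\psi(R+t\nabla\xi(Q))-\frac{t(p-1)}2\xi(Q),\qquad\mathcal T(Q)\ugdef2\nabla\psi(R+t\nabla\xi(Q)).
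\]
The map $\mathcal T:\cQ\to\cQ$ is increasing in $Q$, $t$ and $R$. Suppose that $Q'=\mathcal T(Q)$ is comparable with $Q$. The analogue of \eqref{dirconv} for $\psi$, and the identity $Q\cdot\nabla\xi(Q)=p\,\xi(Q)$, give
\[
\mathcal P(t,R,Q')-\mathcal P(t,R,Q)\geq\frac t2\big[\xi(Q')-\xi(Q)-\nabla\xi(Q)\cdot(Q'-Q)\big]\geq0 .
\]
The iterates of such a $Q$ converge monotonically to a fixed point. In particular fixed points exist, as we may start from $Q=0$. Let $\mathcal G(t,R)$ be the maximum of $\mathcal P(t,R,\cdot)$ over the fixed points. It is upper semicontinuous, $\mathcal G(\theta,0)=D_b(\tau)$, and we have shown that
\begin{equation}\label{tarski}
\mathcal G(t',R')\geq\mathcal P(t',R',Q)
\end{equation}
whenever $Q$ is a fixed point at $(t,R)$ and $(t',R')$ is comparable with $(t,R)$.

\smallskip\noindent{\bf Lower bound.}
Let $\widetilde D(t,R)$ be the average of $D_N(t,R+r\,\id)$ over $r\in[0,\rho]$, and $\widetilde Q=2\nabla_R\widetilde D\in\cQ$. Lemma \ref{lem_HJ} and \eqref{cheb} give $2\partial_t\widetilde D\geq\xi(\widetilde Q)-\rho^3$. Choose $C_1\geq\sup_\cQ\tr\nabla\xi$ and consider the barrier
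\[
\mathcal B(t,R)\ugdef-\log\det\big((\theta'-t)\id-R^{11}\big)-\log\big(1-t-\tr R/C_1\big)\geq0
\]
on the subset of $\cD$ where both arguments are positive. By \eqref{speed}, $\partial_t\mathcal B\geq\nabla\xi(Q)\cdot\nabla_R\mathcal B$ for all $Q\in\cQ$.

For $\delta>0$ the function $\mathcal G-\widetilde D-\delta(\mathcal B+t)$ attains its maximum at some $(t,R)$. Suppose that $t>0$, and let $Q$ be a maximizing fixed point there. At $(t,R,Q)$ we have $2\nabla_R\mathcal P=Q$ and $2\partial_t\mathcal P=\xi(Q)$. Increasing $R$, or decreasing $t$, and using \eqref{tarski}, we find for large $N$
\[
Q\leq\widetilde Q+2\delta\nabla_R\mathcal B,\qquad\xi(Q)\geq2\partial_t\widetilde D+2\delta(\partial_t\mathcal B+1)>\xi(\widetilde Q)+2\delta\,\partial_t\mathcal B .
\]
But for some $Q'$ on the segment from $Q$ to $\widetilde Q$,
\[
\xi(Q)-\xi(\widetilde Q)=\nabla\xi(Q')\cdot(Q-\widetilde Q)\leq2\delta\,\nabla\xi(Q')\cdot\nabla_R\mathcal B\leq2\delta\,\partial_t\mathcal B,
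\]
a contradiction. So the maximum is attained at $t=0$, where $\mathcal G=\psi$, and it is at most $o(1)$. Evaluating at $(\theta,0)$ and letting $\delta\to0$ yields $\liminf D_N(\theta,0)\geq D_b(\tau)$.

\smallskip\noindent{\bf Upper bound.}
For $r\in[\rho,2\rho]$ solve, backward in time,
\[
\partial_tR_r(t)=-\nabla\xi\big(Q_N(t,R_r(t))\big),\qquad R_r(\theta)=r\,\id .
\]
We have $R_r(t)\geq r\,\id$ and, by \eqref{speed}, $t\,\id+R_r(t)^{11}\leq(\theta+r)\id$. So the solution exists on $[0,\theta]$. Since $R\mapsto\nabla\xi(Q_N(t,R))$ is increasing, Picard iteration of the linearized equation gives $\partial_rR_r(t)\geq\id$.

Fix a finite spanning set $\mathcal E$ of matrices $0\leq e\leq\id$, and put $v=\rho^2$. Let
\begin{align*}
a(r)&\ugdef\sum_{e\in\{0\}\cup\pm\mathcal E}\int_0^\theta\mathrm{err}_N(t,R_r(t)+ve)\,dt,\\
a'(r)&\ugdef\tr\big[Q_N(\theta,(r+v)\id)-Q_N(\theta,(r-v)\id)\big].
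\end{align*}
By Lemma \ref{lem_HJ} and monotonicity, the average of $a(r)/v+a'(r)$ over $r$ is $O(\rho)$. Fix an $r$ where this quantity is $O(\rho)$, and write $R(t)=R_r(t)$ and $Q(t)=Q_N(t,R(t))$.

For $e\in\pm\mathcal E$ let $\phi(t)=D_N(t,R(t)+ve)-D_N(t,R(t))$ and $Q^e(t)=Q_N(t,R(t)+ve)$. Up to the error terms,
\[
2\phi'(t)=\xi(Q^e)-\xi(Q)-\nabla\xi(Q)\cdot(Q^e-Q),
\]
which is nonnegative by \eqref{dirconv}. As $D_N$ is convex in the direction $e$,
\[
v\,e\cdot Q(t)\leq2\phi(t)\leq2\phi(\theta)+a(r)\leq v\,e\cdot Q(\theta)+v\,a'(r)+a(r).
\]
Both signs of $e$ are allowed, so $\sup_t|Q(t)-Q(\theta)|=O(\rho)$.

Take any subsequence along which $Q(\theta)$ converges, say to $Q$. Then $R(0)\to\theta\nabla\xi(Q)$. Convexity in the directions $\pm\mathcal E$, together with $R(0)\geq\rho\,\id$ and $|D_N(0,\cdot)-\psi|\leq\rho^4$, gives $Q(0)-2\nabla\psi(R(0))\to0$. So $Q$ solves \eqref{fixed}. Integrating $\frac d{dt}D_N(t,R(t))$, which is $-\frac{p-1}2\xi(Q(t))$ up to the error term, we conclude that $D_N(\theta,0)\to\mathcal P(\theta,0,Q)\leq D_b(\tau)$.
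\end{proof}

\section{The Gibbs variational principle}

In this section we prove Theorem \ref{teor_Gibbs}. Posterior averages now refer to $b=I$ and $R=0$. For an $N$-planting, $\Lambda_\bx$ and $\cZ_\tau$ denote the densities with respect to $\gamma$ of $G^\tau$ given $\bx$, and of $G^\tau$. They are the functions of Section \ref{sec_planted} after the rescaling by $\sqrt\theta$.

We use two classical inequalities, valid for $\gamma$ and for its projection on any subspace. By Talagrand's inequality \cite{t2}, the Knothe-Rosenblatt map $\mathsf T$ which sends a measure $\rho\ll\gamma$ to $\gamma$ satisfies
\begin{equation}\label{T2}
\int|\mathsf T(A)-A|^2\rho(dA)\leq\frac2N\relen\rho\gamma .
\end{equation}
The HWI inequality \cite[Corollary 20.13]{villani} states that, with $\mathcal W_2$ the quadratic Wasserstein distance,
\begin{equation}\label{HWI}
\relen\rho\gamma\leq\relen{\rho'}\gamma+\mathcal W_2(\rho,\rho')\Big(\int\Big|\nabla\log\frac{d\rho}{d\gamma}\Big|^2d\rho\Big)^{1/2}.
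\end{equation}

An \emph{$m$-exploration} of a tensor $A$ is a sequence of successively finer partitions $\alpha_0,\dots,\alpha_m$ of $[N]$, repetitions allowed, all of whose cells have at least $N/m$ sites. Each $\alpha_j$ must be a measurable function of some initial data and of the previous observations $\Pi_{\alpha_0}A,\dots,\Pi_{\alpha_{j-1}}A$.

A \emph{shape} is a planting without its parameter $\theta$. A family of shapes is \emph{bounded} if $|X|$, $\max|h|$, $|B|$ and $1/\min\pi$ are bounded. With $\bx'$ a posterior sample, put
\[
M\ugdef\la P_{\bx'}\ra .
\]
The large eigenvalues of $M$ describe the directions which different posterior samples have in common. We first show that a bounded exploration, started from the planted labels, finds all of these directions.

\begin{prop}\label{prop_local}
Fix a bounded family of shapes, $\delta\in(0,1/4)$ and $\eta>0$. There is an $m$ such that the following holds for large $N$. Let $\tau$ be an $N$-planting with shape in the family and with $\theta$ uniform on $[1-2\delta,1-\delta]$, and fix $\bx$. Then some $m$-exploration of $G^\tau$, with initial data $(\tau,\bx)$ and starting from the cells of $\bx$, ends in a partition $\beta$ with
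\[
\PP\big[\|P_\beta^\perp M\|>\eta\big]\leq\eta .
\]
\end{prop}

\begin{proof}
Write $G^\tau=\sqrt\theta K(\bx)+\mathsf SZ$ with $\mathsf S=\id-(1-\sqrt{1-\theta})\Pi^1_\bx$, and regard $M$ as a function of the standard Gaussians $g=\sqrt NZ$. If $\beta$ refines the cells of $\bx$, then $\Pi_\beta Z=\mathsf S^{-1}(\Pi_\beta G^\tau-\sqrt\theta K(\bx))$. So we may explore $Z$ instead of $G^\tau$.

\smallskip\noindent{\bf Step 1: reduction to bounded degree.}
Consider the planted process $(A_t)_{t<1}$ of Section \ref{sec_planted}, with $R=0$. The posterior mean $M_t$ of $P_{\bx'}$ is a martingale with $|M_t|^2\leq k$. Hence the average over $\theta$ of $\E|M_\theta-M_{\theta-s}|^2$ is at most $ks/\delta$. By symmetry the same holds given $\bx$.

Given $\bx$, the coordinates of $A_t$ in a suitable orthonormal basis are independent Brownian motions or bridges, with drift. Their correlations between the times $\theta-s$ and $\theta$ are at most $\sqrt{1-s}$. Let $M^{\leq n}$ be the part of degree at most $n$ in the Hermite expansion of $M=M_\theta$. Conditioning on $A_{\theta-s}$ contracts the squared norm of each higher Hermite polynomial by a factor $(1-s)^n$ or less, so
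\[
\big(1-(1-s)^n\big)\,\E|M-M^{\leq n}|^2\leq\E|M_\theta-M_{\theta-s}|^2 .
\]
Choosing $s$ small and then $n$ large, we see that it suffices to prove the claim for $M^{\leq n}$ with $n$ fixed.

\smallskip\noindent{\bf Step 2: derivatives.}
The entries $NM_{ij}$ are posterior means of bounded functions. We claim that for all $e_1,\dots,e_r\in[N]^p$,
\begin{equation}\label{deriv}
\big\|\partial_{g_{e_1}}\cdots\partial_{g_{e_r}}NM_{ij}\big\|_{L^2}\leq C_rN^{-r(p-1)/2}.
\end{equation}
The columns of $\mathsf S$ have bounded $\ell^1$ norm. So it suffices to show that each derivative with respect to an entry of $G^\tau$ contributes a factor $N^{1-p/2}$.

The function $\log\Lambda_{\bx'}$ is quadratic, with Hessian $-N\theta(1-\theta)^{-1}\Pi^1_{\bx'}$, whose entries are $O(N^{2-p})$. For the first derivatives, consider
\[
\E\big[\la|N^{p/2-1}\partial_e\log\Lambda_{\bx'}|^q\ra\,\big|\,\bx\big].
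\]
By Bayes' rule, \eqref{grad} and Lemma \ref{lem_basic} iii), its average over $\bx$ is bounded. By symmetry it depends on $\bx$ only through the labels of the sites in $e$, and each possible value of these labels has probability bounded below. So it is bounded for every $\bx$. Differentiating the posterior mean and applying H\"older's inequality gives \eqref{deriv}.

\smallskip\noindent{\bf Step 3: reduction to trees.}
A \emph{diagram} has finitely many vertices coloured by $X$, one root or two distinct roots, and a multiset of edges, which are ordered $p$-tuples of vertices. Every non-root vertex lies on an edge. For a diagram $\Gamma$ with $v$ non-root vertices put
\[
\Psi_\Gamma(i,j)\ugdef N^{-v/2}\sum_\phi\ :\!\prod_eg_{\phi(e)}\!:\,,
\]
where the colons denote the Wick product, and $\phi$ runs over the colour preserving injections into $[N]$ which send the roots to $i,j$. For one root we write $\Psi_\Gamma(i)$.

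Distinct Wick monomials are orthogonal, and each colour occupies a positive fraction of the sites. So, when the roots have the right colours, the $L^2$ norm of $\Psi_\Gamma$ lies between two positive constants. If we allow $v_0$ of the $v$ non-root vertices to be isolated, the sum without its normalization has $L^2$ norm
\begin{equation}\label{count}
O\big(N^{(v+v_0)/2}\big).
\end{equation}
The edges of a connected diagram can be ordered so that each one meets the vertices seen before, starting from a root. Each edge then brings at most $p-1$ new vertices. A connected diagram with one root is a \emph{tree} if each edge brings exactly $p-1$.

The matrix $M$ is equivariant under the permutations which preserve $\bx$. Therefore
\[
NM_{ij}^{\leq n}=\sum_\Gamma c_\Gamma\Psi_\Gamma(i,j),\qquad i\neq j,
\]
an orthogonal sum over finitely many diagrams, with bounded coefficients. Let $T$ be the component of the first root in $\Gamma$, with $r$ edges and $v$ non-root vertices. In $\E[NM_{ij}\Psi_\Gamma(i,j)]$, fix $\phi$ on $T$ and integrate by parts in the variables of $\phi(T)$ only. The normalized sum over the remainder of $\Gamma$ does not involve these variables, and is bounded in $L^2$. So \eqref{deriv} gives $c_\Gamma=O(N^{(v-r(p-1))/2})$. This is $O(N^{-1/2})$ unless $T$ is a tree which does not contain the second root.

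In the latter case, with $\Gamma'=\Gamma\setminus T$, we claim that
\begin{equation}\label{factor}
\Psi_T(i)\Psi_{\Gamma'}(j)=\Psi_\Gamma(i,j)+O_{L^2}(N^{-1/2}).
\end{equation}
Pairs of injections with disjoint images give $\Psi_\Gamma(i,j)$. In the other terms $l\geq1$ vertices of $T$ are identified with vertices of $\Gamma'$. By the product formula for Wick monomials, some coinciding edges of $T$ and $\Gamma'$ are then paired and deleted. By \eqref{count} such a term is $O(N^{(v_0-l)/2})$. Only identified vertices can become isolated, so $v_0\leq l$. If $v_0=l$, every identified vertex is an isolated non-root vertex. All its edges in $T$ are then paired, so all its neighbours in $T$ are identified as well. As $T$ is connected, its root would be identified, a contradiction. This proves \eqref{factor}.

For a tree $T$ with $r$ edges, let
\[
y_T(i)\ugdef N^{-r(p-1)/2}\sum_\phi\prod_eg_{\phi(e)},
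\]
with an ordinary product, and a sum over all colour preserving maps, injective or not, which send the root to $i$. Split this sum according to the vertices which $\phi$ identifies, and expand into Wick monomials. A term arises from a quotient of $T$ with $v$ non-root vertices by deleting $l$ pairs of coinciding edges, which leaves $v_0$ of these vertices isolated.

Merge each of the $l$ pairs into a single edge, and order the resulting $r-l$ edges as above. This shows that $v\leq(p-1)(r-l)$. Isolated vertices can only be brought by merged edges, so $v_0\leq(p-1)l$. By \eqref{count} the term is $O(N^{-1/2})$ unless both bounds are equalities. In that case every edge brings $p-1$ vertices, and no undeleted edge meets a vertex brought by a merged edge. The undeleted edges then form a tree $T'$ with $r-2l$ edges, and the term is a bounded deterministic multiple of $\Psi_{T'}$. For $l=0$ it is $\Psi_T$.

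This system is triangular. So each $\Psi_T$ is a bounded linear combination of the $y_{T'}$, up to $O_{L^2}(N^{-1/2})$ in each coordinate. By hypercontractivity all these polynomials have bounded moments, so diagonal entries are negligible. Altogether,
\begin{equation}\label{lowrank}
\E\Big|M^{\leq n}-\frac1N\sum_Ty_Tz_T^\top\Big|=O(N^{-1/2}),
\end{equation}
for finitely many trees $T$ and random vectors $z_T$ with $\E|z_T|_N^2\leq C$.

\smallskip\noindent{\bf Step 4: the exploration.}
The vector $y_T$ is the coordinatewise product of the indicator of the root colour and of one factor $Z_s[y_{T_1},\dots,y_{T_{p-1}}]$ for each edge at the root, where $T_1,\dots,T_{p-1}$ are the subtrees attached to this edge. So all $y_T$ are computed by boundedly many products and contractions.

We carry these operations out approximately. Before each operation, clip its inputs at a large level. Before a contraction, also round them to a fine grid and refine the current partition by the level sets. Inside each old cell, merge the pieces with fewer than $cN$ sites into the largest piece. If $c$ is small, the inputs are close in $|\cdot|_N$ to their projections on the new partition. The contraction of these projections is part of the next observation. At the end, refine once more by the rounded outputs.

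The errors are controlled by \eqref{inj} and the moment bounds on the $y_T$. Choosing the clipping levels and accuracies from the last operation back to the first, we make all $|P_\beta^\perp y_T|_N$ as small as we wish, in probability, with $m$ independent of $N$. The claim follows from \eqref{lowrank}.
\end{proof}

Call $\Phi$ \emph{smooth} if it is a smooth function of finitely many integrals of bounded smooth functions with bounded derivatives. For such $\Phi$, the partial derivatives of $N\Phi(L_{N,\sigma})$ in the entries of $G$ are $O(N^{1-p/2})$. In particular $\Phi(L_{N,\sigma})$ and $F_N(\Phi)$ are Lipschitz functions of $G$, uniformly in $N$. The next result is the core of the paper.

\begin{prop}\label{prop_struct}
Let $\Phi$ be smooth. There is a constant $C$ such that for every small $\delta>0$ some $\tau\in\mathcal C_\delta$ satisfies
\[
\Phi(\nu_\tau)-\cR(\tau)\geq\limsup_{N\to\infty}\E F_N(\Phi)-C\sqrt\delta .
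\]
\end{prop}

\begin{proof}
Constants $C$ depend only on $\Phi$ and the model, unless indicated. Put $\epsilon=\delta^6$.

We restrict to the configurations in which every letter occurs at least $\delta N$ times. This can be achieved by resetting $O(\delta N)$ fixed sites, so by \eqref{inj} it lowers $\E F_N(\Phi)$ by at most $C\sqrt\delta$. Let $G\sim\gamma$, and draw $\sigma$ from the restricted Gibbs measure. With $r_N\ugdef\frac1N\relen{\law(\sigma,G)}{\mu_N\otimes\gamma}$ we have
\begin{equation}\label{real}
\E\Phi(L_{N,\sigma})-r_N\geq\E F_N(\Phi)-C\sqrt\delta,\qquad r_N\leq C .
\end{equation}
Given $\sigma$, the tensor $G$ has a density $e^{\mathcal V_\sigma}$ with respect to $\gamma$, and $|\partial_e\mathcal V_\sigma|\leq CN^{1-p/2}$.

\smallskip\noindent{\bf Step 1: a saturated exploration.}
Consider $m$-explorations of $G$ which start from the partition by letters, and whose initial data are $\sigma$ and independent auxiliary randomness. Write $\Pi_j=\Pi_{\alpha_j}$ and $\Pi_{-1}=0$, and let $\cF_j$ be generated by the initial data and $\Pi_0G,\dots,\Pi_jG$. Under $\mu_N\otimes\gamma$, the conditional law of $(\id-\Pi_j)G$ given $\cF_j$ is the projection $\gamma_j$ of $\gamma$ on the range of $\id-\Pi_j$. Under the true law it therefore has density proportional to $e^{\mathcal V_\sigma(G)}$ with respect to $\gamma_j$. Define the \emph{residual entropy} after round $j$ as
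\[
\frac1N\,\E\,H\big(\law((\id-\Pi_j)G\,|\,\cF_j)\,\big|\,\gamma_j\big).
\]
By the chain rule it is at most $r_N$. In round $j$ it decreases by $1/N$ times the mean entropy, relative to the Gaussian, of the conditional law of $(\Pi_j-\Pi_{j-1})G$ given $\cF_{j-1}$.

Let $\varrho_N(m)$ be the infimum of the final residual entropy over all $m$-explorations, $m\geq1/\delta$. It decreases in $m$. Pass to a subsequence along which $\E F_N(\Phi)$ tends to its upper limit and every $\varrho_N(m)$ converges. The limits are monotone and bounded. So we can fix $m$, and for each $N$ an $m$-exploration, with the following property:
\begin{equation}\label{sat}
\parbox{0.82\textwidth}{for every fixed $m'$ and all large $N$, no continuation to an $m'$-exploration lowers the residual entropy by more than $\epsilon$.}
\end{equation}
Let $\alpha=\alpha_m$.

\smallskip\noindent{\bf Step 2: the labels.}
Number the cells of $\alpha$ and let $f$ be the matrix of their indicators, normalized so that $f^\top f=N\id$. Then $\Pi_\alpha G$ has the form of $K$ in \eqref{planted}, with $h(\bx)$ replaced by $h^G=P_\alpha^\perp G[f]$ and with a tensor $B^G$ of norm at most $C(m)\|G\|$. We claim that the entries of $h^G$ have fourth moments at most $C(m)$.

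Such an entry is $\sqrt N\,G\cdot(U\otimes P_\alpha^\perp e_i)$, where $U$ is a unit tensor which is a product of normalized cell indicators; we write the distinguished slot last. Decompose $\Pi_\alpha G$ into the increments $A_j=(\Pi_j-\Pi_{j-1})G$. In the product with $A_j$ we may replace $U$ by $P_{\alpha_j}^{\otimes(p-1)}U$. This is a combination, with coefficients at most one, of the analogous unit tensors $U'$ of $\alpha_j$. Replacing then $P_\alpha^\perp e_i$ by $e_i$ costs at most $\sqrt m\,|A_j|\leq C(m)\|G\|$. It remains to bound
\[
y=\sqrt N\,G\cdot U'',\qquad U''=(\id-\Pi_{j-1})(U'\otimes e_i).
\]
The tensor $U''$ is $\cF_{j-1}$-measurable, has Euclidean norm at most one and $\ell^1$ norm at most $CN^{(p-1)/2}$. Gaussian integration by parts, given $\cF_{j-1}$, yields
\[
\E y^4\leq3\E y^2+N^{-1/2}\E\big[|y|^3|U''\cdot\nabla\mathcal V_\sigma|\big]\leq3\E y^2+C\E|y|^3,
\]
and the claim follows.

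Now round $B^G$ and the rows of $h^G$ to finite grids. Give each site the label formed by its cell and its rounded row. Replace every label which is carried by fewer than $cN$ sites by the most frequent label of the same cell. Finally let $h$ be the rounded row, recentered on each cell. This defines an $\cF_m$-measurable shape and label vector $\bx$. By the moment bounds, the grids and $c$ can be chosen, independently of $N$, so that $\E|\Pi_\alpha G-K(\bx)|^2\leq\epsilon'$, where $\epsilon'\leq\epsilon$ will be fixed in Step 3 in terms of $m$ and $\delta$. The shape lies in a bounded family, and takes at most polynomially many values in $N$.

\smallskip\noindent{\bf Step 3: energy and cost.}
Complete the shape to a planting $\tau$ by an independent $\theta$, uniform on $[1-2\delta,1-\delta]$. Let $Z',Z''\sim\gamma$ be independent of everything so far. Let $G^*$ be a tensor which, given $(\cF_m,\theta,Z',Z'')$, is distributed as $\Pi_\alpha G+(\id-\Pi_\alpha)Z$. Its coupling with $G$ will be chosen in Step 4. Put
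\begin{equation}\label{def_Gtau}
\Delta_0\ugdef\Pi_\alpha G-K(\bx)-\Pi^0_\alpha Z',\qquad G^\tau\ugdef\sqrt\theta\,(G^*-\Delta_0)+\sqrt{1-\theta}\,Z'' .
\end{equation}
Given $(\cF_m,\theta)$, this tensor has exactly the law \eqref{planted}. Also $\E|\Delta_0|^2\leq2\epsilon'$ for large $N$.

The local fields of $\sigma$ depend only on the image of the disorder under $\Pi_0$, and $\Pi_0G^*=\Pi_0G$. Hence $\E|\Pi_0(G^\tau-G)|\leq C\sqrt\delta$, and for large $N$
\begin{equation}\label{energy}
\E\Phi(\nu_\tau)\geq\E\Phi(L_{N,\sigma})-C\sqrt\delta .
\end{equation}

Fix $\theta$ for the moment. The kernel which explores $G$, resamples the unexplored part, and returns $(\sigma,\sqrt\theta G^*+\sqrt{1-\theta}Z'')$ preserves $\mu_N\otimes\gamma$. So the law of this pair has relative entropy at most $Nr_N$. We compare it with the law of $(\sigma,G^\tau)$ by \eqref{HWI}, conditionally on $\sigma$. By convexity of the Fisher information, the mean of the integral in \eqref{HWI} is at most
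\[
\E|\nabla\log\Lambda_\bx(G^\tau)|^2\leq N^2\,\E\big[|K(\bx)|^2+|\cU|/\delta\big]\leq N^2C(m,\delta),
\]
where the constant does not depend on the grids. For $\epsilon'$ small enough, the law of $(\sigma,G^\tau)$ thus has relative entropy at most $N(r_N+\delta)$.

Apply to this pair a uniform permutation of the sites which preserves $\kappa$. The relative entropy does not increase, and the law becomes a mixture of polynomially many planted laws. The relative entropy of such a mixture is at least the mean of the relative entropies minus $O(\log N)$. Therefore, for every $\theta\in[1-2\delta,1-\delta]$ and large $N$,
\begin{equation}\label{cost}
\E[\cR^N(\tau)\,|\,\theta]\leq r_N+2\delta .
\end{equation}

Let $u_{\bx'}\ugdef N^{-1}\nabla\log\Lambda_{\bx'}(G^\tau)$. By \eqref{grad} and Lemma \ref{lem_basic} i), $\E[|\la u_{\bx'}\ra|^2\,|\,\tau]=2\theta\,\partial_\theta D^N(\tau)$. Averaging over $\theta$, and using $0\leq D^N\leq\cR^N$ and \eqref{cost} at $\theta=1-\delta$, we get
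\begin{equation}\label{fisher}
\E|\la u_{\bx'}\ra|^2\leq C/\delta .
\end{equation}
It is essential that this bound does not depend on $m$.

\smallskip\noindent{\bf Step 4: the coupling.}
Fix $\eta>0$ and consider the exploration of $G^\tau$ given by Proposition \ref{prop_local}, with final partition $\beta$. By \eqref{def_Gtau} it can be run by observing $G^*$, if $\cF_m,\theta,Z',Z''$ are known.

We construct $G^*$ from $G$ while running it. In each round, the new partition is chosen from the components of $G^*$ built so far. We observe the new component of $G$ and apply to it the Knothe-Rosenblatt map from its conditional law to the Gaussian. The result is the new component of $G^*$. After the last round we do the same with $(\id-\Pi_\beta)G$.

Each new component of $G^*$ is Gaussian given the past, so $G^*$ has the required conditional law. Moreover, the partitions are functions of $\theta,Z',Z''$ and of the earlier observations of $G$. They thus form a continuation of the exploration of $G$. By \eqref{T2} and \eqref{sat}, the difference $\Delta\ugdef G-G^*$ satisfies, for large $N$,
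\begin{equation}\label{coupling}
\E|\Pi_\beta\Delta|^2\leq2\epsilon,\qquad\E|\Delta|^2\leq2r_N\leq C .
\end{equation}

\smallskip\noindent{\bf Step 5: the planting is quiet.}
Given $\theta$, the tensor $\widetilde G=\sqrt\theta G+\sqrt{1-\theta}Z''$ has law $\gamma$. We have $\widetilde G=G^\tau+\Gamma_1+\Gamma_2$, where
\[
\Gamma_1=\sqrt\theta\,(\Pi_\beta\Delta+\Delta_0),\qquad\Gamma_2=\sqrt\theta\,(\id-\Pi_\beta)\Delta .
\]
The first term is small, $\E|\Gamma_1|^2\leq8\epsilon$. The second is not, but it hardly affects the fields of a typical posterior sample:
\begin{equation}\label{chi}
\chi\ugdef\la|\Pi_{\bx'}\Gamma_2|^2\ra\leq p^2\,\|P_\beta^\perp M\|\,|\Delta|^2 .
\end{equation}
To see this, let $P^{(s)}$ denote a projection $P$ applied in all slots except $s$, so that $\Pi_{\bx'}\leq\sum_sP_{\bx'}^{(s)}$. Since $P_\beta^{(s)}\Gamma_2=0$, the tensor $\Gamma_2$ is an orthogonal sum of $p-1$ tensors, each of which is fixed by $P_\beta^\perp$ acting in some slot $l\neq s$. For such a tensor $\Gamma$, keeping only the projection in slot $l$ gives $\la|P^{(s)}_{\bx'}\Gamma|^2\ra\leq\|P_\beta^\perp M\|\,|\Gamma|^2$. The Cauchy-Schwarz inequality yields \eqref{chi}.

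The gradient of $\log\Lambda_{\bx'}$ lies in the range of $\Pi_{\bx'}$, and its Hessian is at least $-N\delta^{-1}\Pi_{\bx'}$. Jensen's inequality for the posterior at $G^\tau$ therefore gives
\begin{equation}\label{dom}
\frac1N\log\cZ_\tau(G^\tau)\leq\frac1N\log\cZ_\tau(\widetilde G)+\Big(|\la u_{\bx'}\ra|\,|\Gamma_1|+\frac{|\Gamma_1|^2}\delta\Big)+\Big(\la|u_{\bx'}|^2\ra^{1/2}\chi^{1/2}+\frac\chi\delta\Big).
\end{equation}
We examine the terms in turn.
\begin{itemize}
\item By Lemma \ref{lem_basic} iii), the left side is $D^N(\tau)+o(1)$ in probability.
\item For each fixed shape $\cZ_\tau(\widetilde G)$ has mean one, and there are polynomially many shapes. So the first term on the right is at most $o(1)$ in probability.
\item By \eqref{fisher} and $\epsilon=\delta^6$, the first bracket has mean at most $C\delta^{5/2}$.
\item The mean of $\la|u_{\bx'}|^2\ra$ is at most $C(m,\delta)$. By \eqref{coupling}, \eqref{chi} and Proposition \ref{prop_local}, the second bracket is as small as we wish in probability if $\eta$ is small.
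\end{itemize}
For small $\delta$, suitable $\eta$ and large $N$, we conclude that $\PP[D^N(\tau)>\delta]\leq\delta$.

Combine this with \eqref{real}, \eqref{energy} and \eqref{cost}. Since $\Phi(\nu_\tau)-\cR^N(\tau)\leq\sup\Phi$, there is a realization $\tau_N$ with
\[
D^N(\tau_N)\leq\delta,\qquad\Phi(\nu_{\tau_N})-\cR^N(\tau_N)\geq\E F_N(\Phi)-C\sqrt\delta .
\]
The shapes lie in a bounded family, so $\tau_N$ converges along a further subsequence. By Proposition \ref{prop_RS} the limit has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teor_Gibbs}]
The function $\fJ$ is lower semicontinuous by construction, and nonnegative by Proposition \ref{prop_RS}. Let $\Phi$ be smooth.

We begin with the lower bound. Let $\tau\in\mathcal C_\delta$, and approximate it by $N$-plantings $\tau_N$, for every large $N$. Insert the conditional law of $\sigma$ given $G^{\tau_N}$ in the Gibbs variational inequality. By the chain rule, the mean free energy with disorder $G^{\tau_N}$ is at least $\Phi(\nu_\tau)-\cR^N(\tau_N)-o(1)$. By \eqref{T2}, replacing $G^{\tau_N}$ by $G$ changes this mean by at most $C\sqrt{D^N(\tau_N)}$. Proposition \ref{prop_RS} gives
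\[
\liminf_{N\to\infty}\E F_N(\Phi)\geq\Phi(\nu_\tau)-\cR(\tau)-C\sqrt\delta .
\]
Hence $\liminf\E F_N(\Phi)\geq\sup(\Phi-\fJ)$.

For the upper bound, let $\tau_\delta$ be given by Proposition \ref{prop_struct}. The coupling just used, together with \eqref{inj}, shows that the second moments of the $\nu_{\tau_\delta}$ are bounded. Let $\nu$ be their limit along a sequence $\delta\to0$. Then $\fJ(\nu)\leq\liminf\cR(\tau_\delta)$, and so $\limsup\E F_N(\Phi)\leq\Phi(\nu)-\fJ(\nu)$.

By Gaussian concentration and Borel-Cantelli, $F_N(\Phi)\to\sup(\Phi-\fJ)$ almost surely. For $\nu\notin\cK$ there are smooth $\Phi$ which vanish on $\cK$ and are arbitrarily large at $\nu$, so $\fJ(\nu)=\infty$. By the Stone-Weierstrass theorem, countably many smooth functionals are dense in $C(\cK)$. Thus \eqref{BG} holds almost surely for all continuous $\Phi$ at once. This Laplace principle, whose rate function has compact level sets, implies the large deviation principle \cite[Theorem 1.2.3]{de}.
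\end{proof}

\section{The quenched complexity}

In this section we prove Theorem \ref{teor_compl}. The empirical distribution does not see $o(N)$ unstable spins, and our task is to remove them at a small cost in entropy.

Let $\zeta(t)=\sum_q\beta_q^2t^q$, so that $\E H_N(\sigma)H_N(\sigma')=N\zeta(\sigma\cdot\sigma'/N)$. With $\sigma^{(i)}$ obtained by flipping spin $i$, put
\[
\st_i(\sigma)\ugdef\tfrac12\big(H_N(\sigma)-H_N(\sigma^{(i)})\big),\qquad\st_i^\circ(\sigma)\ugdef\sigma_i\partial_iH_N(\sigma).
\]
Thus $\sigma$ is metastable if and only if $\st(\sigma)\geq0$. Positive and negative parts of vectors are taken coordinatewise. Taylor's formula gives, uniformly,
\begin{equation}\label{cov}
\E\,\st_i(\sigma)\st_j(\sigma')=\delta_{ij}\,\sigma_i\sigma_i'\,\zeta'(\sigma\cdot\sigma'/N)+O(1/N).
\end{equation}

\begin{lem}\label{lem_unif}
For each $\eta>0$ there is an $r>0$ such that, outside an event of exponentially small probability, every $\sigma$ satisfies $|\st(\sigma)-\st^\circ(\sigma)|\leq C$ and $\#\{i:|\st_i(\sigma)|\leq r\}\leq\eta N$.
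\end{lem}

\begin{proof}
The difference $\st_i-\st_i^\circ$ is a bounded combination of the derivatives $\partial_i^lH_N$, $l\geq2$. These have variance $O(N^{-1})$, and covariance $O(N^{-3})$ at distinct sites. So the covariance matrix of $\st-\st^\circ$ has norm $O(1/N)$. Gaussian concentration and a union bound give the first claim.

The covariance matrix of $\st(\sigma)$ is $(\zeta'(1)+o(1))\id$ plus a nonnegative multiple of the all-ones matrix. So $n$ given coordinates all lie in $[-r,r]$ with probability at most $(Cr)^n$. A union bound over configurations and sets of sites gives the second claim.
\end{proof}

\begin{lem}\label{lem_L2}
Let $0<a<\mathcal S(e)$ and $\eta>0$. Outside an event of exponentially small probability, at least $e^{aN}$ configurations satisfy
\[
d(\sigma)\ugdef|\st^\circ(\sigma)_-|_N+|H_N(\sigma)/N-e|\leq\eta .
\]
\end{lem}

\begin{proof}
Let $a<a'<\mathcal S(e)$ and $\mathcal F=\frac1N\log\sum_\sigma e^{-Nd(\sigma)/\eta}$. This is an $O(N^{-1/2})$-Lipschitz function of the couplings. The configurations with $d(\sigma)>\eta$ contribute less than one to the sum. By Gaussian concentration it thus suffices to show that $\liminf\E\mathcal F\geq a'$.

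Fix $\delta>0$. By Theorem \ref{teor_Gibbs}, with probability tending to one there are $e^{a'N}$ configurations with $|H_N/N-e|\leq\delta$ and with $\st_i^\circ\geq-\delta$ outside some set of $\lfloor\delta N\rfloor$ sites. There are at most $e^{\delta'N}$ such sets, where $\delta'\to0$ with $\delta$. So there is a deterministic set $U$ which serves for $e^{(a'-\delta')N}$ of these configurations, with probability at least $\frac12e^{-\delta'N}$.

Resample all couplings which have an index in $U$. Setting the spins in $U$ to zero changes $H_N/N$, and $\nabla H_N$ in the norm $|\cdot|_N$, by $O(\sqrt\delta)$. By \eqref{inj} this holds for all $\sigma$, and for both the old and the new disorder, except with probability $2e^{-N}$. So the energy per site and the stabilities outside $U$ change by $O(\sqrt\delta)$ in the same sense. The new stabilities in $U$ are centered Gaussians, independent of the old disorder. By Markov's inequality, with conditional probability at least $1/2$ they contribute $O(\sqrt\delta)$ to $d(\sigma)$ for at least half of our configurations.

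Thus $\mathcal F\geq a'-\delta'-C\sqrt\delta/\eta$ with probability at least $\frac18e^{-\delta'N}$. By Gaussian concentration, $\E\mathcal F$ is at least this value minus $C\sqrt{\delta'}/\eta$. Let $\delta\to0$.
\end{proof}

The next lemma says that, in a large family of configurations, fresh disorder repairs a fixed fraction of the defects for many members of the family.

\begin{lem}\label{lem_push}
For every $a>0$ there are $c_*\in(0,1/3)$ and $C_*$ such that the following holds for large $N$. Let $C_*\log N\leq D\leq c_*N$ and $\ell=C_*\sqrt{\log(N/D)}$. Let $\Sigma$ be a deterministic set of at least $e^{aN}$ configurations, and let $r(\sigma)\in\R^N$ be deterministic vectors with $|r(\sigma)_+|^2\leq D$. Then, with probability at least $1-N^{-3}$, at least $|\Sigma|e^{-D}$ of the $\sigma\in\Sigma$ satisfy
\[
|(r(\sigma)-\ell-\st(\sigma))_+|^2\leq(1-c_*)D .
\]
\end{lem}

\begin{proof}
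Put $d_\sigma=(r(\sigma)-\ell/2)_+$. Then $|d_\sigma|^2\leq D$, and the support $U_\sigma$ of $d_\sigma$ has at most $4D/\ell^2$ sites. Let $X_\sigma=\st(\sigma)\cdot d_\sigma/|d_\sigma|$, or $X_\sigma=\st_1(\sigma)$ if $d_\sigma=0$. Treating the sites inside and outside $U_\sigma$ separately, we get
\begin{equation}\label{push}
|(r(\sigma)-\ell-\st(\sigma))_+|^2\leq|d_\sigma|^2-2|d_\sigma|X_\sigma+\Xi_\sigma^2,
\end{equation}
where
\[
\Xi_\sigma^2\ugdef\sum_{i\in U_\sigma}\st_i(\sigma)^2+\sum_{i=1}^N(|\st_i(\sigma)|-\ell/2)_+^2 .
\]
Let $\eta\in(0,1/2)$, to be chosen below, and $n=\lceil e^{\eta^2D}\rceil$. Choose $c_0>0$ so that each $\sigma$ has $|\sigma\cdot\sigma'|>(1-c_0)N$ for at most $e^{aN/4}$ configurations $\sigma'$. If $c_*\leq a/4$, we can greedily cover at least half of $\Sigma$ by disjoint groups of $n$ configurations, within which $|\sigma\cdot\sigma'|\leq(1-c_0)N$. By \eqref{cov} and the bound on the supports, distinct members of a group satisfy
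\[
\E(X_\sigma-X_{\sigma'})^2\geq2\big(\zeta'(1)-\zeta'(1-c_0)\big)-O(c_*)\geq\zeta'(1)-\zeta'(1-c_0)>0,
\]
provided that $c_*$ is small. Sudakov's minoration and Gaussian concentration show that the maximum of $X_\sigma$ over a group is at least $c_1\eta\sqrt D$, except with probability $e^{-c_2\eta^2D}$.

For $C_*$ large in terms of $\eta$ we have $\E\Xi_\sigma^2\leq C(D/\ell^2+Ne^{-\ell^2/C})\leq\eta^2D$. By \eqref{cov}, $\Xi_\sigma$ is a $C$-Lipschitz function of the couplings. So its maximum over a group is at most $C_2\eta\sqrt D$, except with probability $e^{-\eta^2D}$. The constants $c_1,c_2<1/2$ and $C_2>1$ depend only on $a$ and $\zeta$.

Choose $\eta=c_1/C_2^2$. On the two good events, the maximizer of $X_\sigma$ makes the right side of \eqref{push} at most $(1-2c_1\eta+C_2^2\eta^2)D=(1-c_1\eta)D$. We take $c_*\leq c_1\eta$. If $C_*$ is large, Markov's inequality shows that at least half of the groups are good, with probability at least $1-N^{-3}$. This gives at least $|\Sigma|/(4n)\geq|\Sigma|e^{-D}$ configurations.
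\end{proof}

\begin{proof}[Proof of Theorem \ref{teor_compl}]
By Lemma \ref{lem_unif}, for every $\delta>0$ and large $N$ all metastable states satisfy $\int\mathfrak s_-\,dL_{2N,\sigma}\leq\delta$. This condition and the condition $\int\mathfrak e\,d\nu\in\overline O$ define a compact subset of $\cK$. The upper bound follows from Theorem \ref{teor_Gibbs} on letting $\delta\to0$, by lower semicontinuity of $\fJ$.

For the lower bound, let $O$ be an open interval, $e\in O$, $0<a<\mathcal S(e)$ and $0<\eta<a/2$. We show that $\mathcal M_N(O)\geq e^{(a-\eta)N}$ outside an event of summable probability. This suffices, by Borel-Cantelli applied to intervals with rational endpoints.

Take $c_*,C_*$ from Lemma \ref{lem_push} for $a/2$, and let $\rho=(1-c_*)^{1/4}$. Choose $\vartheta\in(0,c_*]$ with $\vartheta/(1-\rho^2)\leq\eta$. For a small $b>0$ put
\[
D_j=\vartheta\rho^{2j}N,\qquad\ell_j=C_*\sqrt{\log(N/D_j)},\qquad b_j=b\rho^j,
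\]
and define the margins
\[
m_0=2\sum_{j\geq0}b_j\ell_j,\qquad m_{j+1}=m_j-b_j\ell_j\geq m_0/2 .
\]
The ratio $m_0/b$ is finite and depends neither on $N$ nor on $b$. Let $n=O(\log N)$ be the first index with $D_n<C_*\log N$. With independent copies $H',H^{(0)},H^{(1)},\dots$ of $H_N$, we have in law
\[
H_N=\sqrt{1-\epsilon}\,H'+\sum_{j<n}b_jH^{(j)},\qquad\epsilon=\sum_{j<n}b_j^2\leq\frac{b^2}{1-\rho^2}.
\]
Let $\st^j$ be the stability vector of $\sqrt{1-\epsilon}\,H'+\sum_{l<j}b_lH^{(l)}$. We construct decreasing sets $\Sigma_j$, determined by $H',H^{(0)},\dots,H^{(j-1)}$, such that
\begin{equation}\label{induction}
|\Sigma_j|\geq\exp\Big(aN-\sum_{l<j}D_l\Big),\qquad|(m_j-\st^j(\sigma))_+|^2\leq b_j^2D_j\quad\text{for }\sigma\in\Sigma_j .
\end{equation}

For $j=0$ we use
\[
|(m_0-\st^0)_+|^2\leq4m_0^2\,\#\{i:|\st_i^0|\leq m_0\}+4|\st^0_-|^2 .
\]
By Lemma \ref{lem_unif}, if $b$ is small the first term is at most $b^2\vartheta N/2$ for every $\sigma$. By Lemmas \ref{lem_unif} and \ref{lem_L2}, applied to $H'$, there is a set $\Sigma_0$ of at least $e^{aN}$ configurations for which the second term is at most $b^2\vartheta N/2$ and $|H'/N-e|\leq b$.

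For the induction step, condition on the past and apply Lemma \ref{lem_push} to $H^{(j)}$, with $r=(m_j-\st^j)/b_j$. Since $(1-c_*)b_j^2D_j=b_{j+1}^2D_{j+1}$, we obtain \eqref{induction} for $j+1$. The total probability of failure is $O(N^{-3}\log N)$.

At the end $|\Sigma_n|\geq e^{(a-\eta)N}$, and $b_n^2D_n=O(N^{-1}\log^2N)$. For large $N$, every $\sigma\in\Sigma_n$ therefore has $\st^n_i(\sigma)\geq m_0/4>0$ at all sites, and is metastable for $H_N$. Finally, $\sum_jb_jH^{(j)}$ is $\sqrt\epsilon$ times a copy of $H_N$, so $\max_\sigma|H_N-H'|\leq CN\sqrt\epsilon$ outside an event of exponentially small probability. For small $b$ the energies of all $\sigma\in\Sigma_n$ thus lie in $O$, and the theorem follows.
\end{proof}

\end{document}
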